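\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\pinch}{\mathcal{P}}
\newcommand{\opnorm}[1]{\left\| #1 \right\|_{\mathrm{op}}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\inner}[2]{\langle #1, #2 \rangle}

\title{Group representations that resist random sampling the longest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how large the average of a nontrivial irreducible representation over $t$ uniformly random group elements can be. Over all finite groups and all such representations of dimension at most $d$, the largest expected operator norm is
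\[
\Phi\Bigl(\frac{\log\log d}{t}\Bigr)+O\Bigl(\frac{1}{\sqrt t}\Bigr),
\]
uniformly in $d$ and $t$. Here $\Phi(h(x))=2\sqrt{x(1-x)}$, where $h$ is the binary entropy, and $\Phi=1$ beyond $\log 2$. The groups $S_3^n$ are extremal. This gives the number of random elements needed to reach any fixed norm $\eps<1$, including the leading constant. It closes a gap left by Lovett, Moore and Russell and proves a sharp form of a conjecture of Zhao.
\end{abstract}

\section{Introduction}

By the Alon--Roichman theorem~\cite{AR94}, $O(\log|G|/\eps^2)$ random elements of a finite group $G$ are likely to give a Cayley graph whose nontrivial eigenvalues are at most $\eps$. The proofs of Landau and Russell~\cite{LR04} and of Loh and Schulman~\cite{LS04} treat one nontrivial irreducible representation $\rho$ at a time. Write
\begin{equation}\label{eq:lambda}
\lambda_t(\rho)=\Exp_{g_1,\ldots,g_t}\opnorm{\frac1t\sum_{i=1}^t\rho(g_i)},
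\end{equation}
where the $g_i$ are independent and uniform in $G$. If $\rho$ has dimension $d$, the matrix Chernoff bound used in those proofs gives $\lambda_t(\rho)\le\eps$ for some $t=O(\log(2d)/\eps^2)$.

Wigderson~\cite[Conjecture 2.8.4]{Wig10} asked whether a bounded number of elements always keeps $\lambda_t(\rho)$ away from $1$. Lovett, Moore and Russell~\cite{LMR15} showed that it does not. For a fixed nonabelian group $K$ with trivial center, the groups $G=K^n$ have representations that require $\Omega(\log\log|G|)$ elements. They left open the gap between $\log\log|G|$ and $\log|G|$. Zhao~\cite{Zhao17} obtained a lower bound of the same order for the affine group of $\F_p$, valid for every choice of the elements, and conjectured that $O(\log\log|G|)$ random elements always suffice. When $t$ exceeds a sufficiently large power of $\log d$, the universality theorems of Brailovskaya and van Handel~\cite{BvH24} give much finer information. We know of no published general upper bound for $t=o(\log d)$. This leads to the following question: \emph{Given $d$ and $t$, how large can $\lambda_t(\rho)$ be?}

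We answer it for all $d$ and $t$, up to an additive error $O(1/\sqrt t)$. Logarithms are natural unless a base is shown. Let $h(x)=-x\log x-(1-x)\log(1-x)$, and define
\[
\psi(\eps)=h\Bigl(\frac{1-\sqrt{1-\eps^2}}{2}\Bigr)\qquad(0\le\eps\le1).
\]
Let $\Phi:[0,\log2]\to[0,1]$ be the inverse of $\psi$, so that $\Phi(h(x))=2\sqrt{x(1-x)}$, and put $\Phi=1$ on $[\log 2,\infty)$. We prove two bounds, with absolute implied constants.
\begin{itemize}
\item Every irreducible representation $\rho$ of $S_3^n$ of dimension $d\ge4$ satisfies
\[
\lambda_t(\rho)\ge\Phi\Bigl(\frac{\log\log d}{t}\Bigr)-O\Bigl(\frac1{\sqrt t}\Bigr).
\]
Moreover, the norm is exactly $1$ with high probability as long as $9t2^t\le\log_2d$. The precise statement is Theorem~\ref{thm:lower}.
\end{itemize}
For the $n$th tensor power of the two-dimensional representation of $S_3$, the bound of~\cite{LMR15} gives norm $1$ up to $t=(1-o(1))\log_6n$. Ours extends this to $t=(1-o(1))\log_2n$ and describes the decay of the norm after that point. Our main result is that no representation of any group decays more slowly.
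\begin{itemize}
\item Every nontrivial irreducible representation $\rho$ of dimension at most $d$, where $d\ge3$, satisfies
\[
\lambda_t(\rho)\le\Phi\Bigl(\frac{\log\log d}{t}\Bigr)+O\Bigl(\frac1{\sqrt t}\Bigr).
\]
The precise statement, with a tail bound, is Theorem~\ref{thm:upper}.
\end{itemize}

Let $T(d,\eps)$ be the least $t$ for which $\lambda_t(\rho)\le\eps$ for all nontrivial irreducible representations of finite groups of dimension at most $d$. For fixed $0<\eps<1$, the two bounds give
\begin{equation}\label{eq:T-fixed}
T(d,\eps)=\frac{\log\log d}{\psi(\eps)}+O_\eps\bigl(\sqrt{\log\log d}\bigr).
\end{equation}
Thus the largest norm begins to drop at $t\sim\log_2\log d$, and it reaches $1/2$ at about $4.07\log\log d$. Uniformly in $d\ge4$ and $0<\eps\le1/4$, they give
\begin{equation}\label{eq:T-uniform}
T(d,\eps)=\Theta\left(\frac1{\eps^2}\Bigl(1+\frac{\log\log d}{\log(1/\eps)}\Bigr)\right).
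\end{equation}
For small $\eps$ this is less than the $\eps^{-2}\log\log d$ that one would guess by analogy with the Alon--Roichman theorem. For instance, $\lambda_t(\rho)=O_c(1/\sqrt t)$ as soon as $t\ge(\log d)^c$, for any fixed $c>0$. The same formulas hold if $d$ bounds the order of the group rather than the dimension (Corollary~\ref{cor:T}), so Zhao's conjecture follows.

The function $\Phi$ is familiar from the first linear programming bound for binary codes~\cite{MRRW77}. It gives the largest eigenvalue of a Hamming ball in terms of its volume, and balls are asymptotically optimal among subsets of the cube; see Friedman and Tillich~\cite{FT05}, Samorodnitsky~\cite{Sam08}, and Bollob\'as, Lee and Letzter~\cite{BLL18}. Our lower bound finds a Hamming ball with about $(\log d)/t$ points inside the representation. For the upper bound we expose the $g_i$ one at a time and maintain a positive matrix $A$, replacing it at each step by roughly the sum of $A$ and a random conjugate of $A$. Irreducibility keeps the normalized trace of $\e^A$ under control, so $\log A$ cannot grow much beyond $\log\log d$. On the other hand, a vector that has correlation $\eps$ with its image under the new element gains $\psi(\eps)$ in the quadratic form of $\log A$. The use of the Golden--Thompson inequality to control $\e^A$ follows Ahlswede and Winter~\cite{AW02}. The estimate for the gain is an operator analogue of the two-point inequality behind~\cite{Sam08}.

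Two questions remain. When $\log d\le t^{O(1)}$, our error term is as large as the main term, so we obtain the order of the norm but not its constant. What is that constant? Also, is $\Phi$ still the answer if the $g_i$ are chosen to minimize the norm, as in~\cite{Zhao17}? Our upper bound applies to that problem, but our construction does not.

\subsection*{Notation and matrix inequalities}

All representations are unitary. A scalar added to or compared with a matrix stands for that multiple of the identity, and $\preceq$ is the semidefinite order. We write $[t]=\{1,\ldots,t\}$.

Let $\rho$ be nontrivial and irreducible, of dimension $d$, and let $g$ be uniform. For every $d\times d$ matrix $X$, Schur orthogonality gives
\begin{equation}\label{eq:schur}
\Exp\rho(g)=0,\qquad \Exp\rho(g)X\rho(g)^*=\frac{\tr X}{d},\qquad \Exp|\tr(\rho(g)X)|^2=\frac{\tr X^*X}{d}.
\end{equation}
It also gives
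\begin{equation}\label{eq:schur2}
\opnorm{\Exp\rho(g)X\rho(g)}\le\opnorm{X}/d.
\end{equation}
Indeed, this expectation vanishes unless $\rho=J\bar\rho J^*$ for a unitary $J$, and then it equals $(XJ)^{\mathsf T}J^*/d$.

To work with Hermitian matrices, we put
\[
U(g)=\begin{pmatrix}0&\rho(g)\\ \rho(g)^*&0\end{pmatrix},\qquad U_i=U(g_i),\qquad M_S=\sum_{i\in S}U_i,\qquad M=M_{[t]}.
\]
Each $U(g)$ is a Hermitian unitary, and $\opnorm M=\opnorm{\sum_i\rho(g_i)}$. On $2d\times2d$ matrices we use the normalized trace $\tau=\tr/(2d)$ and the norms $\norm X_p=\tau(|X|^p)^{1/p}$. These satisfy H\"older's inequality and increase with $p$ to $\norm X_\infty=\opnorm X$. A matrix is \emph{even} if its two off-diagonal $d\times d$ blocks vanish. Conjugation by $U(g)$ preserves even matrices, and~\eqref{eq:schur} implies
\begin{equation}\label{eq:twirl}
\Exp U(g)=0,\qquad \Exp U(g)XU(g)\preceq2\tau(X)\quad\text{for even }X\succeq0.
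\end{equation}

We use the following standard facts~\cite{Bha97}. On positive definite matrices, $\log$ and the square root preserve $\preceq$, and inversion reverses it. For Hermitian $X$ and $Y$, the Golden--Thompson inequality states that $\tau(\e^{X+Y})\le\tau(\e^X\e^Y)$. We also use Hayashi's pinching inequality~\cite{Hay02}: if at most $r$ orthogonal projections $P_j$ sum to the identity and $\pinch(X)=\sum_jP_jXP_j$, then
\begin{equation}\label{eq:pinching}
X\preceq r\,\pinch(X)\qquad\text{for all }X\succeq0.
\end{equation}
Finally, if $X$ is Hermitian, $P$ is an orthogonal projection and $1\le p<\infty$, then
\begin{equation}\label{eq:jensen}
\norm{PXP}_p^p\le\tau(P|X|^p).
\end{equation}
To see this, sum the inequality $|\inner v{Xv}|^p\le\inner v{|X|^pv}$ over an orthonormal basis of the range of $P$ consisting of eigenvectors of $PXP$.

\section{Remarks on entropy and Hamming balls}

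This section contains the facts about $\psi$ and $\Phi$ that the two proofs require. The convexity of $\psi$ is well known; it appears, for example, in Wootters' work on entanglement~\cite{Woo98}.

\begin{lemma}\label{lem:psi}
The function $\psi$ is increasing and convex, $\psi'\le1$, and $\psi(\eps)\sim\frac12\eps^2\log(1/\eps)$ as $\eps\to0$. The function $\Phi$ is nondecreasing, concave and subadditive. For $t\ge36$ we have $\Phi(\log(9t)/t)\le3/\sqrt t$.
\end{lemma}

\begin{proof}
With $\eps=1/\cosh u$, differentiation gives $\psi'(\eps)=u/\sinh u$. This lies in $(0,1]$ and decreases with $u$. The asymptotic formula follows from $h(x)\sim x\log(1/x)$. Hence $\Phi$ is nondecreasing and concave, and it is subadditive because $\Phi(0)=0$. For $t\ge36$ we have $h(2/t)\ge\log(t^2/4)/t\ge\log(9t)/t$, while $\Phi(h(2/t))\le2\sqrt{2/t}$.
\end{proof}

Let $B_k=\{I\subseteq[t]:|I|\le k\}$ be the Hamming ball, viewed as a graph in which $I$ and $J$ are adjacent when $|I\triangle J|=1$. The next estimate is standard (compare~\cite{FT05,BLL18}). We prove it in the uniform form that we need.

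\begin{lemma}\label{lem:ball}
Let $0\le x\le1/2$ and $k=\lfloor xt\rfloor$. Then $|B_k|\le\e^{th(x)}$, and the largest adjacency eigenvalue of $B_k$ is at least $t\Phi(h(x))-8\sqrt t$.
\end{lemma}

\begin{proof}
The first claim is the usual entropy bound for a sum of binomial coefficients. For the second, $\sqrt k\ge\sqrt{xt}-1$ gives $2\sqrt{k(t-k)}\ge t\Phi(h(x))-2\sqrt t$. So it suffices to find an eigenvalue at least $2\sqrt{k(t-k)}-6\sqrt t$, and we may assume $k\ge1$.

Let $u_j$ be the normalized indicator vector of the sets of size $j$. The entry of the adjacency operator between $u_{j-1}$ and $u_j$ is $\sqrt{j(t-j+1)}$. With $\ell=\lceil\sqrt k\rceil$, the Rayleigh quotient of $u_{k-\ell+1}+\cdots+u_k$ is at least
\[
2\Bigl(1-\frac1\ell\Bigr)\sqrt{(k-\ell)(t-k)}\ge2\sqrt{k(t-k)}\Bigl(1-\frac1\ell-\frac\ell k\Bigr)\ge2\sqrt{k(t-k)}-6\sqrt t.\qedhere
\]
\end{proof}

The same function enters the upper bound through an operator inequality.

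\begin{lemma}\label{lem:two-point}
Let $U$ be a Hermitian unitary, and let $a$ be a positive definite matrix with $a+UaU\preceq1$. Then every unit vector $\xi$ satisfies
\[
-\inner\xi{(\log a)\xi}\ge\psi\bigl(|\inner\xi{U\xi}|\bigr).
\]
\end{lemma}

\begin{proof}
Put $b=(1+a-UaU)/2$. Then $a\preceq b$ and $UbU=1-b$. Thus the eigenvalues of $b$ lie in $(0,1)$, and $U$ exchanges the eigenspaces for $x$ and $1-x$. Let $\mu(x)$ be the squared norm of the component of $\xi$ in the eigenspace for $x$. Then
\[
|\inner\xi{U\xi}|\le\sum_x\sqrt{\mu(x)\mu(1-x)}.
\]
Let $\nu(x)=(\mu(x)+\mu(1-x))/2$, a probability distribution, and let $\pi_x=\mu(x)/(2\nu(x))$ on its support. We use in turn the monotonicity of $\log$, Gibbs' inequality and the convexity of $\psi$:
\begin{align*}
-\inner\xi{(\log a)\xi}&\ge-\sum_x\mu(x)\log x
=\sum_x\nu(x)\bigl(-\pi_x\log x-(1-\pi_x)\log(1-x)\bigr)\\
&\ge\sum_x\nu(x)h(\pi_x)=\sum_x\nu(x)\,\psi\bigl(2\sqrt{\pi_x(1-\pi_x)}\bigr)
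\ge\psi\Bigl(\sum_x\sqrt{\mu(x)\mu(1-x)}\Bigr).
\end{align*}
Since $\psi$ is increasing, the lemma follows.
\end{proof}

\section{An extremal construction}

We use the groups $S_3^n$ from~\cite{LMR15}, with a different analysis.

\begin{theorem}\label{thm:lower}
Let $\rho$ be an irreducible representation of $S_3^n$ of dimension $d=2^m\ge4$. For every $t\ge1$,
\[
\lambda_t(\rho)\ge\Phi\Bigl(\frac{\log\log d}{t}\Bigr)-\frac{12}{\sqrt t}
\]
and
\[
\Pr_{g_1,\ldots,g_t}\left[\opnorm{\frac1t\sum_{i=1}^t\rho(g_i)}=1\right]\ge1-3\cdot6^t\exp\Bigl(-\frac m{3\cdot2^t}\Bigr).
\]
Both bounds also hold with $(\rho(g_i)+\rho(g_i^{-1}))/2$ in place of $\rho(g_i)$.
\end{theorem}

Let $\zeta$ be a primitive cube root of unity. In a suitable orthonormal basis $\{e_s:s=\pm1\}$, the two-dimensional representation of $S_3$ consists of the six maps $e_s\mapsto\zeta^{as}e_{bs}$, with $a\in\F_3$ and $b\in\{\pm1\}$. The representation $\rho$ is a tensor product of $m$ such factors and $n-m$ one-dimensional factors. It therefore has an orthonormal basis $\{e_s:s\in\{\pm1\}^m\}$ in which
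\begin{equation}\label{eq:monomial}
\rho(g_i)e_s=\delta_i\,\zeta^{a_i\cdot s}\,e_{b_is}.
\end{equation}
Here $\delta_i=\pm1$, the vectors $a_i\in\F_3^m$ and $b_i\in\{\pm1\}^m$ are independent and uniform, and sign vectors are multiplied coordinatewise. For $I\subseteq[t]$ write $b_I=\prod_{i\in I}b_i$.

We first find a point $s$ around which all the powers of $\zeta$ in~\eqref{eq:monomial} are trivial. The argument combines characters with convexity, in the manner of the additive basis theorem of Alon, Linial and Meshulam~\cite{ALM91}.

\begin{lemma}\label{lem:flat}
Let $0\le k\le t$ and $\gamma=\exp(-m/(3|B_k|))$. With probability at least $1-2\cdot6^t\gamma$, there is an $s\in\{\pm1\}^m$ such that $a_i\cdot(b_Is)=0$ in $\F_3$ for all $i\in[t]$ and $I\in B_k$.
\end{lemma}

\begin{proof}
Let $a^{(j)}\in\F_3^t$ and $b^{(j)}\in\{\pm1\}^t$ list the $j$th coordinates of the $a_i$ and of the $b_i$. Let $V$ be the space of maps $f:\{\pm1\}^t\to\F_3^t$ of the form $f(z)=\sum_{I\in B_k}c_I\prod_{i\in I}z_i$ with $c_I\in\F_3^t$. Expanding each equation in characters of $\F_3$, we find that the fraction of vectors $s$ that solve the system is
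\[
\frac1{|V|}\sum_{f\in V}\prod_{j=1}^m\Exp_{s_j=\pm1}\zeta^{s_j\,a^{(j)}\cdot f(b^{(j)})}
=\frac1{|V|}\sum_{f\in V}\Bigl(-\frac12\Bigr)^{w(f)},
\]
where $w(f)$ counts the $j$ with $a^{(j)}\cdot f(b^{(j)})\ne0$. If there is no solution, then $\sum_{f\ne0}2^{-w(f)}\ge1$.

Let $\beta(f)$ be the fraction of the cube on which $f\ne0$. Each $j$ contributes to $w(f)$ independently, with probability $2\beta(f)/3$. By Markov's inequality, the probability that there is no solution is at most
\[
\sum_{f\ne0}\bigl(1-\beta(f)/3\bigr)^m\le\sum_{f\ne0}\e^{-m\beta(f)/3}.
\]

For $y\in\{\pm1\}^t$, let $n_y(f)$ be the number of points within Hamming distance $k$ of $y$ at which $f\ne0$. Then $\beta(f)=\Exp_yn_y(f)/|B_k|$. Restriction to the ball around $y$ is a bijection from $V$ to the set of all $\F_3^t$-valued functions on that ball. Indeed, the multilinear monomials of degree at most $k$ in the variables $(1-y_iz_i)/2\in\{0,1\}$ have a unitriangular evaluation matrix there. By convexity,
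\[
\sum_{f\ne0}\e^{-m\beta(f)/3}\le\Exp_y\sum_{f\ne0}\gamma^{n_y(f)}\le(1+3^t\gamma)^{|B_k|}-1\le\e^{6^t\gamma}-1.
\]
This is at most $2\cdot6^t\gamma$ if $6^t\gamma\le1$. Otherwise there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $k$. The $2^t$ products $b_I$ are distinct except with probability at most $2^{t-m}\le6^t\gamma$. So with probability at least $1-3\cdot6^t\gamma$ they are distinct and Lemma~\ref{lem:flat} provides a vector $s$. In that case the vectors $v_I=\bigl(\prod_{i\in I}\delta_i\bigr)e_{b_Is}$, for $I\subseteq[t]$, are orthonormal, and
\[
\rho(g_i)v_I=v_{I\triangle\{i\}}\qquad(i\in[t],\ I\in B_k).
\]
The compression of $\sum_i\rho(g_i)$ to the span of $\{v_I:I\in B_k\}$ is then the adjacency matrix of $B_k$. The same is true of its Hermitian part. Taking $k=t$ proves the second bound.

For the first bound we may assume $t\ge36$. Note that $\log d\le m$. By Lemma~\ref{lem:psi} we may also assume $m\ge9t$. Choose $x\in[0,1/2]$ with
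\[
h(x)=\min\Bigl(\log2,\ \frac{\log m-\log(9t)}t\Bigr),
\]
and let $k=\lfloor xt\rfloor$. Then $|B_k|\le m/(9t)$, so $3\cdot6^t\gamma\le3\e^{-t}\le1/\sqrt t$. Lemma~\ref{lem:ball} and the subadditivity of $\Phi$ give
\[
\lambda_t(\rho)\ge\Phi(h(x))-\frac9{\sqrt t}\ge\Phi\Bigl(\frac{\log m}t\Bigr)-\frac{12}{\sqrt t}.\qedhere
\]
\end{proof}

\section{The norm on a small subspace}

From now on $\rho$ is any nontrivial irreducible representation, of dimension $d$, and no constant depends on $\rho$ or on the group. In this section we prove the upper bound, without an error term, on any fixed subspace of very small relative dimension.

\begin{proposition}\label{prop:compress}
Let $t$ be larger than a suitable absolute constant, and suppose that $d\ge3$ and $\log\log d\le t$. Fix a set $S\subseteq[t]$ and an even orthogonal projection $\Pi$ with $\tau(\Pi)\le\exp(-t^5)$. With probability at least $1-t^{-2}$,
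\[
\opnorm{\Pi M_S\Pi}\le t\,\Phi\Bigl(\frac{\log\log d}t\Bigr).
\]
\end{proposition}

We would like to pass from a matrix $A$ to $A+UAU$ and apply Lemma~\ref{lem:two-point} to their ratio. However, these two matrices need not commute. The next lemma enlarges $A+UAU$ to a matrix that commutes with $A$ and nearly commutes with $U$, at little cost in the trace of its exponential.

\begin{lemma}\label{lem:update}
Let $N>0$, and let $A\succeq N$ be an even Hermitian matrix with at most $r$ distinct eigenvalues. For each $U=U(g)$ there is an even Hermitian matrix $W$ such that
\begin{enumerate}
\item $W\succeq A+UAU$,
\item $\tau(\e^W)\le2r\,\tau(\e^AU\e^AU)$, and
\item $\inner\xi{(\log W-\log A)\xi}\ge\psi\bigl(|\inner\xi{U\xi}|\bigr)-\log(2r)/N$ for every unit vector $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pinch$ be the pinching by the spectral projections of $A$, and let $\mathcal T(X)=\pinch(UXU)$. Both maps preserve positivity, evenness and the trace. Define
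\[
Y=\e^{A+UAU},\qquad Z=\sum_{j\ge0}2^{-j}\,\mathcal T^j(\pinch(Y)),\qquad W=\log(rZ).
\]
Then $Z$ is even and positive definite, $\tau(Z)=2\tau(Y)$, and
\[
Z=\pinch(Y)+\tfrac12\pinch(UZU).
\]
In particular $Z$, and hence $W$, commutes with $A$. By~\eqref{eq:pinching}, the same identity gives
\[
Y\preceq rZ\qquad\text{and}\qquad UZU\preceq2rZ.
\]
Taking logarithms in the first inequality proves statement~1. Statement~2 follows from $\tau(\e^W)=2r\tau(Y)$ and the Golden--Thompson inequality.

Put $\Delta=\log(2r)$ and $\widetilde W=UWU$. The second inequality gives $\widetilde W\preceq W+\Delta$, and conjugating by $U$ gives $W\preceq\widetilde W+\Delta$. Since $W\succeq N$,
\[
\widetilde W^{1/2}\preceq(W+\Delta)^{1/2}\preceq W^{1/2}+\frac\Delta{2\sqrt N},
\]
and the same holds with $W$ and $\widetilde W$ exchanged. Therefore $Q=\widetilde W^{-1/2}W^{1/2}$ satisfies
\[
\opnorm{Q-1}=\opnorm{\widetilde W^{-1/2}(W^{1/2}-\widetilde W^{1/2})}\le\delta,\qquad\text{where }\delta=\frac\Delta{2N}.
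\]
Now let $a=W^{-1/2}AW^{-1/2}$ and $b=W^{-1/2}UAUW^{-1/2}$. Both are positive definite, $a+b\preceq1$ by statement~1, and $UaU=QbQ^*$. Hence
\[
a+UaU\preceq a+b+2\delta+\delta^2\preceq(1+\delta)^2\le\e^{\Delta/N}.
\]
Apply Lemma~\ref{lem:two-point} to $\e^{-\Delta/N}a$. Since $A$ and $W$ commute, $\log a=\log A-\log W$, and we obtain statement~3.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compress}]
We may assume $S=[\ell]$ with $\ell\le t$. Put $N=t^2$ and $r=3t^2$. Call an even Hermitian matrix $A$ a \emph{weight} if $A\succeq N$, it has at most $r$ distinct eigenvalues, and $\tau(\e^A)\le\e^{2N}$. The last condition alone implies
\begin{equation}\label{eq:ceiling}
A\preceq2N+\log(2d)\le3N\log d\le N\e^{2t}.
\end{equation}
The matrix $A_0=t^5\Pi+N(1-\Pi)$ is a weight, since $\tau(\e^{A_0})\le1+\e^N$.

For $x>0$, let $f(x)$ be the largest number of the form $N\e^{j/t}$, with $j\ge0$ an integer, that is at most $y=\max(N,x-4N)$. Since $f(x)\ge\e^{-1/t}y$ and $x\le y+4N\le5y$, we have
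\begin{equation}\label{eq:rounding}
f(x)\ge\e^{-1/t}x-4N\qquad\text{and}\qquad\log f(x)\ge\log x-\frac1t-\frac{20N}x.
\end{equation}

Suppose that we have built a weight $A_{i-1}$ from $g_1,\ldots,g_{i-1}$. Let $W_i$ be the matrix constructed in Lemma~\ref{lem:update} from $A_{i-1}$ and $U_i$, and set $A_i=f(W_i)$. By statement~2 and~\eqref{eq:twirl},
\[
\Exp_{g_i}\tau(\e^{W_i})\le4r\,\tau(\e^{A_{i-1}})^2\le4r\,\e^{4N}.
\]
Thus $\tau(\e^{W_i})\le\e^{5N}$, except with probability at most $4r\e^{-N}$. When this bound holds,
\[
\tau(\e^{A_i})\le\e^N+\e^{-4N}\tau(\e^{W_i})\le\e^{2N}.
\]
By~\eqref{eq:ceiling}, the matrix $A_i$ then has at most $2t^2+1\le r$ distinct eigenvalues, so it is a weight. Hence all of $A_0,\ldots,A_\ell$ are weights, except with probability at most $4rt\e^{-N}\le t^{-2}$. Assume from now on that they are.

By~\eqref{eq:rounding} and statement~1, $A_i\succeq\e^{-1/t}A_{i-1}-4N$. Iterating, and using $A_i\succeq N$, gives $A_i\succeq A_0/\e-4tA_i$. So $A_i\succeq A_0/(15t)$ for every $i$, and therefore $W_i\succeq A_0/(15t)$ as well. If $\xi$ is any unit vector in the range of $\Pi$, it follows that
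\[
\inner\xi{W_i^{-1}\xi}\le15t\,\inner\xi{A_0^{-1}\xi}=15t^{-4}.
\]
Combining this with~\eqref{eq:rounding} and statement~3, we get
\[
\inner\xi{(\log A_i-\log A_{i-1})\xi}\ge\psi\bigl(|\inner\xi{U_i\xi}|\bigr)-\frac{\log(2r)}{t^2}-\frac1t-\frac{300}{t^2}
\ge\psi\bigl(|\inner\xi{U_i\xi}|\bigr)-\frac2t.
\]
Summing over $i$ and applying~\eqref{eq:ceiling} to $A_\ell$ yields
\[
\sum_{i=1}^\ell\psi\bigl(|\inner\xi{U_i\xi}|\bigr)\le\log(3t^2\log d)-5\log t+2\le\log\log d.
\]
Since $\psi$ is increasing and convex with $\psi(0)=0$, the left side is at least $t\,\psi(|\inner\xi{M_S\xi}|/t)$. This holds for all unit vectors $\xi$ in the range of $\Pi$, and $M_S$ is Hermitian, so the proposition follows.
\end{proof}

\section{The behavior of arbitrary representations}

It remains to find a subspace to which Proposition~\ref{prop:compress} applies. We spend a small random subset of the $g_i$ on this. An extreme eigenvector of $M$ is an approximate eigenvector of a random partial sum, and we will show that a partial sum has very few large eigenvalues. For $2\le p\le\infty$, define
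\[
F_p(t)=\bigl(\Exp\norm M_p^2\bigr)^{1/2}.
\]
This is nondecreasing in $p$. By Jensen's inequality and $\Exp U_i=0$, it is also nondecreasing in $t$. Since $\Exp M^2=t$, we have $\sqrt t\le F_p(t)\le t$.

\paragraph{Decoupling}
Fix $2\le p<\infty$ and $0<\theta\le1$. Let $S$ contain each element of $[t]$ with probability $\theta$, independently of the other elements and of the $g_i$. Put $y=\e\norm{M_S}_p$, and let $\Pi$ be the spectral projection of $|M_S|$ for the interval $(y,\infty)$. Then $\Pi$ is even, because $M_S^2$ is, and $\tau(\Pi)\le\e^{-p}$ by Markov's inequality. Moreover, $\Pi$ depends only on $S$ and on the $g_i$ with $i\in S$.

\begin{lemma}\label{lem:decouple}
In this setting let $2\le q\le\infty$, and put $\bar y=(\Exp y^2)^{1/2}$ and $\bar z=\bigl(\Exp\norm{\Pi M_{[t]\setminus S}\Pi}_q^2\bigr)^{1/2}$. Then
\[
(1-\theta)F_q(t)\le\bar z+\bar y+\frac{6(\bar y^2+\theta t)}{\theta^2F_q(t)}.
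\]
\end{lemma}

\begin{proof}
The case $q=\infty$ follows by taking a limit, so let $q<\infty$ and $q'=q/(q-1)$. Fix the $g_i$, put $\Lambda=\norm M_q$, and suppose for now that $\Lambda>0$. Define
\[
\sigma=\sgn(M)\,(|M|/\Lambda)^{q-1},\qquad\omega=(|M|/\Lambda)^q,\qquad P=1-\Pi,\qquad\eta=\tau(P\omega).
\]
Then $|\sigma|^{q'}=\omega$, $\norm\sigma_{q'}=1$ and $\sigma M=M\sigma=\Lambda\omega$. By H\"older's inequality and~\eqref{eq:jensen},
\[
|\tau(\sigma PMP)|\le\norm{P\sigma P}_{q'}\norm{PMP}_q\le\eta^{1/q'}\cdot\Lambda\eta^{1/q}=\Lambda\eta.
\]
Consequently
\[
\tau(\sigma\Pi M\Pi)=\Lambda-2\Lambda\eta+\tau(\sigma PMP)\ge\Lambda-3\Lambda\eta.
\]
Also $\Pi M_S\Pi=M_S-PM_S$, where $\opnorm{PM_S}\le y$, and $\norm\sigma_1\le1$. Writing $z=\norm{\Pi M_{[t]\setminus S}\Pi}_q$, we obtain
\begin{equation}\label{eq:z}
z\ge\tau\bigl(\sigma\Pi(M-M_S)\Pi\bigr)\ge\Lambda-3\Lambda\eta-\tau(\sigma M_S)-y.
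\end{equation}

To bound $\eta$, let $R=(|M|/\Lambda)^{(q-2)/2}$, with $R=1$ if $q=2$. This matrix does not depend on $S$, and it satisfies $\norm R_2\le1$ and $\norm{PMR}_2^2=\Lambda^2\eta$. Let $D=M_S-\theta M$. Since $U_i^2=1$, we have $\Exp_SD^2=\theta(1-\theta)t$. The identity $\theta PMR=PM_SR-PDR$ now gives
\[
\theta^2\Lambda^2\Exp_S\eta\le2\Exp_Sy^2+2\Exp_S\norm{DR}_2^2\le2\Exp_Sy^2+2\theta t.
\]
Multiply~\eqref{eq:z} by $\Lambda$ and average over $S$. Since $\Exp_S\tau(\sigma M_S)=\theta\Lambda$, the result is
\[
(1-\theta)\Lambda^2\le\Lambda\Exp_S(z+y)+\frac6{\theta^2}\Bigl(\Exp_Sy^2+\theta t\Bigr).
\]
This also holds when $\Lambda=0$. Average over the $g_i$, apply the Cauchy--Schwarz inequality, and divide by $F_q(t)$.
\end{proof}

\paragraph{Low moments}
To make $\tau(\Pi)$ as small as $\exp(-t^5)$, we must bound $F_p(t)$ when $p$ is a large power of $t$. We start with two cases in which standard arguments apply.

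\begin{lemma}\label{lem:base}
If $d\le\sqrt t$, then $F_\infty(t)=O(\sqrt t)$. If $d>\sqrt t$ and $p\ge2$ is an even integer with $p^p\le\sqrt t$, then $F_p(t)\le3\sqrt t$.
\end{lemma}

\begin{proof}
Put $X=\sum_i\rho(g_i)$, and suppose first that $d\le\sqrt t$. For unit vectors $v$ and $w$, the variable $\operatorname{Re}\inner v{\rho(g)w}$ lies in $[-1,1]$. By~\eqref{eq:schur}, it has mean $0$ and variance at most $1/d$. Its moment generating function at $u=d/\sqrt t\le1$ is therefore at most $\e^{u^2/d}$, which gives
\[
\Pr\bigl[\operatorname{Re}\inner v{Xw}>x\sqrt t\bigr]\le\e^{d(1-x)}.
\]
The unit sphere of $\C^d$ has a $1/4$-net of size at most $9^{2d}$, and $\opnorm X\le2\max\operatorname{Re}\inner v{Xw}$, where $v$ and $w$ range over the net. Hence $\Pr[\opnorm X>2x\sqrt t]\le\e^{10-x}$ for $x\ge10$. The first claim follows.

For the second claim, expand
\[
\Exp\norm M_p^p=\sum_{i_1,\ldots,i_p}\frac1d\Exp\tr\bigl(\rho(g_{i_1})\rho(g_{i_2})^*\cdots\rho(g_{i_{p-1}})\rho(g_{i_p})^*\bigr).
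\]
Every term has absolute value at most $1$, and a term vanishes if some index occurs exactly once. At most $p^pt^{p/2-1}$ terms have fewer than $p/2$ distinct indices. In each remaining term every index occurs exactly twice, which defines a pairing of $[p]$. There are at most $2^p$ noncrossing pairings and at most $p^p$ others, and each accounts for at most $t^{p/2}$ terms.

We claim that a term whose pairing has a crossing is at most $1/d$ in absolute value. If some index occupies two positions of the same parity, this follows from~\eqref{eq:schur2} or its adjoint. Otherwise, take indices $i$ and $j$ whose pairs cross. Averaging over $g_i$ by~\eqref{eq:schur} turns the term into $d^{-2}\Exp[\tr V\cdot\tr V']$, where each of the unitary words $V$ and $V'$ contains $g_j$ exactly once. By~\eqref{eq:schur} again, $\Exp|\tr V|^2=\Exp|\tr V'|^2=1$, so the term is at most $d^{-2}$ in absolute value. This proves the claim, and we conclude that
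\[
F_p(t)^p\le\Exp\norm M_p^p\le t^{p/2}\Bigl(2^p+\frac{p^p}d+\frac{p^p}t\Bigr)\le3^pt^{p/2}.\qedhere
\]
\end{proof}

\paragraph{High moments}
We raise the exponent by combining Lemma~\ref{lem:decouple} with the following estimate, whose proof is the argument of~\cite{AW02}.

\begin{lemma}\label{lem:chernoff}
Let $q\ge2$ and $\log q+q/\sqrt t\le p$. For every fixed $S\subseteq[t]$ and every fixed even orthogonal projection $\Pi$ with $\tau(\Pi)\le\e^{-p}$,
\[
\bigl(\Exp\norm{\Pi M_S\Pi}_q^2\bigr)^{1/2}\le2\sqrt t.
\]
\end{lemma}

\begin{proof}
The matrices $X_i=\Pi U_i\Pi$ are independent, with mean $0$ and norm at most $1$. By~\eqref{eq:twirl}, $\Exp X_i^2\preceq2\e^{-p}$. Put $u=q/\sqrt t$, so that $\e^{u-p}\le1/q$. By Taylor's theorem,
\[
\Exp\e^{\pm uX_i}\preceq1+\tfrac12u^2\e^u\Exp X_i^2\preceq1+q/t.
\]
Let $X=\sum_{i\in S}X_i$. Applying the Golden--Thompson inequality once for each $i\in S$ gives $\Exp\tau(\e^{\pm uX})\le\e^q$. Since $|x|^q\le(q/(\e u))^q(\e^{ux}+\e^{-ux})$ for all real $x$, we get $\Exp\norm X_q^q\le2t^{q/2}$. The lemma follows because $q\ge2$.
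\end{proof}

\begin{proposition}\label{prop:moments}
For every $c\ge1$ there is a constant $C_c$ such that $F_p(t)\le C_c\sqrt t$ whenever $2\le p\le t^c$.
\end{proposition}

\begin{proof}
Since $F_p(t)\le t$, we may assume that $t$ is large in terms of $c$. By Lemma~\ref{lem:base}, we may assume $d>\sqrt t$.

Suppose that $2\le p\le q$ and $\log q+q/\sqrt t\le p$. Apply Lemma~\ref{lem:decouple} with $\theta=1/2$. We have $\bar y\le\e F_p(t)$. Conditioning on $S$ and on the $g_i$ with $i\in S$, we get $\bar z\le2\sqrt t$ from Lemma~\ref{lem:chernoff}. Since $\sqrt t\le F_p(t)\le F_q(t)$, it follows that
\begin{equation}\label{eq:boost}
F_q(t)\le2\bigl(2+\e+24\e^2+12\bigr)F_p(t)\le400\,F_p(t).
\end{equation}
Now consider the exponents
\[
p_0=4\lceil\log\log t\rceil,\qquad p_1=(\log t)^2,\qquad p_j=t^{(j-1)/3}\quad(2\le j\le\lceil3c\rceil+1).
\]
For large $t$ they increase, they satisfy $\log p_{j+1}+p_{j+1}/\sqrt t\le p_j$, and $p_0^{p_0}\le\sqrt t$. Lemma~\ref{lem:base} gives $F_{p_0}(t)\le3\sqrt t$. After $\lceil3c\rceil+1$ applications of~\eqref{eq:boost}, we reach an exponent that is at least $t^c$.
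\end{proof}

We can now state and prove the upper bound.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ with the following property. Let $d\ge3$, and let $\rho$ be a nontrivial irreducible representation of a finite group, of dimension at most $d$. For every $t\ge1$,
\[
\lambda_t(\rho)\le\Phi\Bigl(\frac{\log\log d}t\Bigr)+\frac C{\sqrt t}.
\]
Moreover, for every $u\ge0$,
\[
\Pr_{g_1,\ldots,g_t}\left[\opnorm{\frac1t\sum_{i=1}^t\rho(g_i)}>\Phi\Bigl(\frac{\log\log d}t\Bigr)+\frac{C+u}{\sqrt t}\right]\le\e^{-u^2/2}.
\]
\end{theorem}

The group enters the proof only through~\eqref{eq:schur} and~\eqref{eq:schur2}, so the theorem also holds for compact groups with Haar measure.

\begin{proof}
Write $F=F_\infty(t)$, so that $\lambda_t(\rho)\le F/t$. If $\rho$ has dimension at most $2$, then $F\le2F_2(t)=2\sqrt t$. Since $\Phi$ is nondecreasing, we may therefore assume that $\rho$ has dimension exactly $d$. We may also assume that $t$ is large, and that $\log\log d\le t$, as otherwise the bound exceeds $1$. Put $\phi=\Phi((\log\log d)/t)$.

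Apply Lemma~\ref{lem:decouple} with
\[
p=t^5,\qquad q=\infty,\qquad\theta=\sqrt t/F\in[t^{-1/2},1].
\]
Condition on $S$. If $|S|\ge t^{1/4}$, then $p\le|S|^{20}$, and Proposition~\ref{prop:moments} gives $\Exp\norm{M_S}_p^2\le C_{20}^2|S|$. If $|S|<t^{1/4}$, then $\norm{M_S}_p^2\le|S|^2\le\sqrt t\le\theta t$. Averaging over $S$ shows that $\bar y^2=O(\theta t)$.

Next condition on $S$ and on the $g_i$ with $i\in S$. Since $\tau(\Pi)\le\exp(-t^5)$, Proposition~\ref{prop:compress} applies to $\Pi$ and the set $[t]\setminus S$. On its exceptional event the norm is still at most $t$, so $\bar z^2\le(t\phi)^2+1$. As $\theta F=\sqrt t$, Lemma~\ref{lem:decouple} yields
\[
F-\sqrt t\le t\phi+1+O\bigl(\sqrt{\theta t}\bigr)+O\Bigl(\frac t{\theta F}\Bigr)=t\phi+O(\sqrt t).
\]
This proves the first claim.

Changing one $g_i$ changes the norm of the average by at most $2/t$. By the bounded differences inequality~\cite{McD89}, that norm exceeds its mean by more than $u/\sqrt t$ with probability at most $\e^{-u^2/2}$. This proves the second claim.
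\end{proof}

Finally, we combine the two theorems.

\begin{corollary}\label{cor:T}
For $d\ge4$, let $\lambda^*(d,t)$ be the supremum of $\lambda_t(\rho)$ over all nontrivial irreducible representations of finite groups of dimension at most $d$. Then, uniformly in $d$ and $t$,
\begin{equation}\label{eq:profile}
\lambda^*(d,t)=\Phi\Bigl(\frac{\log\log d}t\Bigr)+O\Bigl(\frac1{\sqrt t}\Bigr),
\end{equation}
and $T(d,\eps)$ satisfies~\eqref{eq:T-fixed} and~\eqref{eq:T-uniform}. For $d\ge36$, the same statements hold if the condition on the dimension is replaced by $|G|\le d$.
\end{corollary}

\begin{proof}
Put $L=\log\log d$. In both versions the upper bound in~\eqref{eq:profile} is Theorem~\ref{thm:upper}. For the lower bound, apply Theorem~\ref{thm:lower} to the $2^m$-dimensional irreducible representation of $S_3^m$, with $m=\lfloor\log_2d\rfloor$ or $m=\lfloor\log_6d\rfloor$ respectively. Then $\log\log2^m=L-O(1)$, which changes the value of $\Phi$ by $O(1/\sqrt t)$, by Lemma~\ref{lem:psi}. Let $C'$ be the implied constant in~\eqref{eq:profile}.

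An average of $t+1$ terms is the mean of the averages that omit one term, so $\lambda^*(d,t)$ is nonincreasing in $t$. Fix $0<\eps<1$ and $\kappa>0$, and let $t$ be the integer nearest to $L/\psi(\eps)\pm\kappa\sqrt L$. As $L\to\infty$,
\[
\frac Lt=\psi(\eps)\mp(1+o(1))\frac{\kappa\,\psi(\eps)^2}{\sqrt L}.
\]
By Lemma~\ref{lem:psi}, $\Phi'\ge1$ on $(0,\log2)$. If $\kappa$ is large in terms of $\eps$, then~\eqref{eq:profile} gives $\lambda^*(d,t)<\eps$ for the upper sign and $\lambda^*(d,t)>\eps$ for the lower sign. This proves~\eqref{eq:T-fixed}.

Now let $0<\eps\le1/4$ and $T=T(d,\eps)$. By~\eqref{eq:profile}, $T\le\lceil L/\psi(\eps/2)+(2C'/\eps)^2\rceil$. The sign character of the group of order two has $\lambda_t=\Omega(1/\sqrt t)$, so $T=\Omega(\eps^{-2})$. Hence $t'=\max(T,\lceil(C'/\eps)^2\rceil)$ is $O(T)$. It satisfies $\Phi(L/t')\le2\eps$, so $t'\ge L/\psi(2\eps)$. Both $\psi(\eps/2)$ and $\psi(2\eps)$ are $\Theta(\eps^2\log(1/\eps))$, and~\eqref{eq:T-uniform} follows.
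\end{proof}

\begin{thebibliography}{99}

\bibitem{AW02} R.~Ahlswede and A.~Winter. Strong converse for identification via quantum channels. \emph{IEEE Trans. Inform. Theory} 48 (2002), 569--579.

\bibitem{ALM91} N.~Alon, N.~Linial and R.~Meshulam. Additive bases of vector spaces over prime fields. \emph{J. Combin. Theory Ser. A} 57 (1991), 203--210.

\bibitem{AR94} N.~Alon and Y.~Roichman. Random Cayley graphs and expanders. \emph{Random Structures Algorithms} 5 (1994), 271--284.

\bibitem{Bha97} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem{BLL18} B.~Bollob\'as, J.~Lee and S.~Letzter. Eigenvalues of subgraphs of the cube. arXiv:1605.06360.

\bibitem{BvH24} T.~Brailovskaya and R.~van Handel. Universality and sharp matrix concentration inequalities. arXiv:2201.05142.

\bibitem{FT05} J.~Friedman and J.-P.~Tillich. Generalized Alon--Boppana theorems and error-correcting codes. \emph{SIAM J. Discrete Math.} 19 (2005), 700--718.

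\bibitem{Hay02} M.~Hayashi. Optimal sequence of quantum measurements in the sense of Stein's lemma in quantum hypothesis testing. \emph{J. Phys. A} 35 (2002), 10759--10773.

\bibitem{LR04} Z.~Landau and A.~Russell. Random Cayley graphs are expanders: a simple proof of the Alon--Roichman theorem. \emph{Electron. J. Combin.} 11 (2004), R62.

\bibitem{LS04} P.-S.~Loh and L.~J.~Schulman. Improved expansion of random Cayley graphs. \emph{Discrete Math. Theor. Comput. Sci.} 6 (2004), 523--528.

\bibitem{LMR15} S.~Lovett, C.~Moore and A.~Russell. Group representations that resist random sampling. arXiv:1405.3636.

\bibitem{McD89} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics 1989}, Cambridge University Press, 148--188.

\bibitem{MRRW77} R.~J.~McEliece, E.~R.~Rodemich, H.~Rumsey and L.~R.~Welch. New upper bounds on the rate of a code via the Delsarte--MacWilliams inequalities. \emph{IEEE Trans. Inform. Theory} 23 (1977), 157--166.

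\bibitem{Sam08} A.~Samorodnitsky. A modified logarithmic Sobolev inequality for the Hamming cube and some applications. arXiv:0807.1679.

\bibitem{Wig10} A.~Wigderson. Representation theory of finite groups, and applications. Lecture notes, McGill Invitational Workshop on Computational Complexity, Barbados, 2010.

\bibitem{Woo98} W.~K.~Wootters. Entanglement of formation of an arbitrary state of two qubits. \emph{Phys. Rev. Lett.} 80 (1998), 2245--2248.

\bibitem{Zhao17} Y.~Zhao. Group representations that resist worst-case sampling. arXiv:1705.04675.

\end{thebibliography}

\end{document}
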